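\documentclass[10pt]{article}
\usepackage[a4paper,total={5.9in,9.2in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Ric}{\mathsf{Ric}}
\newcommand{\Rm}{\mathsf{Rm}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Hess}{\mathsf{Hess}\,}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
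\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\m}{\mathfrak{m}}

\title{On the total scalar curvature of non-collapsed manifolds\\ with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $L^1$ norm of the Ricci tensor on manifolds with Ricci curvature bounded below.

If the unit balls near a point have almost Euclidean volume, we bound this norm linearly by the volume deficit and the lower Ricci bound. This extends a continuity theorem of Cucinotta and Mondino from exponents $s<1$ to the endpoint $s=1$.

If a unit ball has volume at least $v>0$, we bound the same norm in terms of $v$, the dimension and the lower Ricci bound. This proves Naber's non-collapsed version of Yau's conjecture in every dimension.

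As consequences, we bound the scalar curvature integrals of manifolds with Euclidean volume growth, and we obtain scalar curvature measures on non-collapsed Ricci limit spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

A problem of Yau \cite{Yau} asks whether a lower bound on the Ricci curvature controls the integral of the scalar curvature $\R$ over a ball. Petrunin \cite{Pet} proved that a lower bound on the sectional curvature does. For the Ricci curvature the answer is negative, as shown recently by Hao--Zhu \cite{HZ} and Xu \cite{Xu} (see also \cite{HCheng}). These examples leave open the non-collapsed version formulated by Naber \cite[Conjecture 2.18]{Nab}:
\begin{equation}\label{eq:Naber}
\Ric\ge-(n-1),\quad \Vol(B_1(p))\ge v>0\qquad\Longrightarrow\qquad\int_{B_1(p)}|\R|\de\Vol\le C(n,v).
\end{equation}

Two kinds of partial results are available. The first concerns exponents $s<1$. Cucinotta and Mondino \cite[Theorem 1.1]{CM} proved that $\fint_{B_1(p)}|\R|^s$ is small if $\Ric\geq-\delta$ and $B_{10}(p)$ is Gromov--Hausdorff close to a Euclidean ball. They deduced \eqref{eq:Naber} with $|\R|^s$ in place of $|\R|$, a result announced earlier by Jiang and Naber. They also explain in \cite[Remark 3.5]{CM} that their method would reach $s=1$ given stronger estimates on harmonic functions, and that those estimates fail. The second kind concerns K\"ahler manifolds. Liu and Sz\'ekelyhidi \cite{LS} treated almost Euclidean balls and polarized manifolds, and Jiang and Liu \cite{JL} proved \eqref{eq:Naber} for all K\"ahler manifolds. Gromov's volume growth conjecture, which also motivated \cite{CM}, has meanwhile been settled \cite{Ge,KZ,Ant,Koi}. It does not imply \eqref{eq:Naber}, since it bounds the volume in terms of a pointwise lower bound on $\R$.

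Our first theorem gives the exponent $s=1$ in the second assertion of \cite[Theorem 1.1]{CM}, with a linear rate. We write $\omega_n$ for the volume of the Euclidean unit ball.

\begin{thm}\label{T1}
For every $n\ge2$ there are $\delta,C>0$ with the following property. Let $\kappa,\vartheta\ge0$ with $\kappa+\vartheta\le\delta$. Let $(M^n,g,p)$ be complete, with $\Ric\ge-\kappa$ and $\Vol(B_1(y))\ge(1-\vartheta)\omega_n$ for all $y\in B_2(p)$. Then
\[
\int_{B_1(p)}|\Ric|\de\Vol\le C(\kappa+\vartheta).
\]
In particular, by volume convergence,
\[
\lim_{\delta\searrow0}\ \sup\Big\{\fint_{B_1(p)}|\R|\de\Vol:\ \Ric\ge-\delta,\ \ \sd_{\rm GH}\big(B_{10}(p),B^{\bb R^n}_{10}(0)\big)\le\delta\Big\}=0.
\]
\end{thm}

The linear rate is optimal, as one sees on the product of $\bb R^{n-2}$ with a smoothed cone of angle close to $2\pi$. Our second theorem is Naber's conjecture.

\begin{thm}\label{T2}
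For every $n\ge2$ and $v>0$ there is $C(n,v)$ such that every complete $(M^n,g,p)$ with $\Ric\ge-(n-1)$ and $\Vol(B_1(p))\ge v$ satisfies
\[
\int_{B_1(p)}|\Ric|\de\Vol\le C(n,v).
\]
\end{thm}

The volume assumption cannot be dropped, by \cite{Xu}. The exponent cannot be raised in either theorem, again because of smoothed cones. We record two applications. The first answers Yau's question for manifolds with Euclidean volume growth.

\begin{corollary}\label{C1}
Let $(M^n,g)$ be complete, with $\Ric\ge0$ and asymptotic volume ratio $\alpha>0$. Then $r^{2-n}\int_{B_r(x)}\R\de\Vol\le C(n,\alpha)(1-\alpha)$ for all $x\in M$ and $r>0$. The constant depends only on $n$ if $\alpha\ge1/2$.
\end{corollary}

\begin{corollary}\label{C2}
Let $(M_j^n,g_j,p_j)$ satisfy the assumptions of Theorem \ref{T2} and converge to $(X,\sd,p)$. Along a subsequence, $\R_{g_j}\Vol_{g_j}$ converges weakly to a signed Radon measure $\mu$ on $X$. The ratio $r^{2-n}|\mu|(B_r(x))$ is bounded for $r\le1$, locally uniformly in $x$, and tends to $0$ as $r\to0$ at every regular point. If $X$ is a smooth Riemannian manifold, then $\mu$ has a locally bounded density.
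\end{corollary}

We do not identify $\mu$, nor do we claim that it is independent of the sequence.

We now describe the proof of Theorem \ref{T1}. Let $\R_k$ be the sum of the $k$ lowest eigenvalues of $\Ric$. Along the Ricci flow, the measure $\R\,\Vol$ diffuses and loses mass at the rate
\[
\R^2-2|\Ric|^2\le2\R\,\R_{n-2}.
\]
In the almost Euclidean case, pseudolocality bounds the total scalar curvature at time $1$, so it suffices to bound the mass lost before that time. We show that $t\R_{n-2}(t)$ is controlled \emph{linearly} by the Bochner energy of the best $n-2$ harmonic coordinates of the initial metric. On average over the curvature measure, this energy is controlled by the drop of the Bishop--Gromov ratio at scale $\sqrt t$. The drops have a small sum over all scales, so only a small fraction of the mass is lost.

For Theorem \ref{T2} we follow the strategy of summing over neck regions, due to Jiang--Naber \cite{JN} and used by Jiang--Liu \cite{JL}, with the neck decomposition of Cheeger--Jiang--Naber \cite{CJN}. In a neck, Bochner's formula controls $\Ric$ in $n-1$ directions. The last direction is handled in \cite{JL} through the complex structure. We handle it by one integration by parts over the whole neck.

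Several other tools are borrowed. The linear control of splitting functions by the drop of a monotone quantity is the sharp cone-splitting principle of \cite{CJN}. Starting a local flow from a conformal completion goes back to \cite{Hoc,He} (see also \cite{LCheng}). The use of the mass-preserving operator $\partial_t-\Delta-\R$ comes from \cite{BCW}, and integral curvature estimates related to Lemma \ref{L:mass}(iii) appear in \cite{LNN}. We use the Bianchi identity as a stationarity condition, in the spirit of \cite{AS}. The covering in Proposition \ref{P:deg} is modelled on \cite[Lemma 3.2]{CM}.

Section \ref{S2} collects the results that we quote. Section \ref{S3} contains the estimates along the Ricci flow. Theorem \ref{T1} is proved in Section \ref{S4}, and Theorem \ref{T2} and the corollaries in Section \ref{S5}.

\section{Preliminaries}\label{S2}

Manifolds are smooth, connected, complete and without boundary. We assume $n\ge3$; the case $n=2$ follows by taking the product with a line. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$. We write $\Psi(\delta)$ for a quantity tending to $0$ with $\delta$, and a number is \emph{dyadic} if it is an integer power of $2$.

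Let $\Ric\ge-\kappa$ with $\kappa\geq0$. We set
\[
\Ric^\kappa:=\Ric+\kappa g\ge0,\qquad\R^\kappa:=\tr\Ric^\kappa,\qquad Q(b):=|\Hess b|^2+\Ric^\kappa(\nabla b,\nabla b).
\]
Then $|\Ric|\le\R^\kappa+n\kappa$. If $\Delta b$ is constant, Bochner's formula reads $\frac12\Delta|\nabla b|^2=Q(b)-\kappa|\nabla b|^2$. The \emph{Gram matrix} of functions $b_1,\dots,b_k$ is $(\langle\nabla b_a,\nabla b_{a'}\rangle)_{a,a'}$.

\begin{definition}
A ball $B_r(x)$ is \emph{$\delta$-regular} if $\kappa r^2\le\delta$ and $\sd_{\rm GH}(B_r(x),B_r^{\bb R^n}(0))\le\delta r$. A harmonic map $u:B_r(x)\to\bb R^k$ with Gram matrix $A$ is a \emph{$(k,\eps)$-splitting map} if $|\nabla u_a|\le2$ and $\fint_{B_r(x)}(|A-\Id|+r^2|\Hess u|^2)\le\eps$.
\end{definition}

We use the Sobolev and Poincar\'e inequalities and the Cheng--Yau gradient estimate freely, together with the following facts from \cite{Col,CC1,CC2,Hon}.
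\begin{itemize}
\item There are cut-off functions $\phi$ at scale $r\le\kappa^{-1/2}$ with $r|\nabla\phi|+r^2|\Delta\phi|\le C$.
\item Volume is continuous under non-collapsed convergence, and a ball of almost maximal volume is almost regular. If $B_r(x)$ is $\delta$-regular, then so is every $B_\rho(y)$ with $y\in B_{r/2}(x)$ and $\rho\le r/2$, with $\Psi(\delta)$ in place of $\delta$.
\item If $\kappa r^2\le\eps$, a $(k,\eps)$-splitting map is close, on a smaller ball, to the projection of a product $\bb R^k\times Y$. Any fixed gradient bound suffices here.
\item Along a non-collapsed converging sequence, functions with constant Laplacians that are locally bounded in $L^1$ subconverge locally uniformly. The limits solve the limit equation, and the Gram matrices converge in $L^1_{\rm loc}$.
\end{itemize}
If $B_{4r}(y)$ is sufficiently regular, the standard bounds for the Dirichlet Green function and its gradient give
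\begin{equation}\label{eq:Green}
|\nabla f|(y)\le\frac Cr\sup_{B_r(y)}|f|+C\int_{B_r(y)}|\Delta f|(z)\,\sd(y,z)^{1-n}\de\Vol(z).
\end{equation}

The next statement combines the existence of splitting maps with the case $k=n$ of the transformation theorem \cite[Theorem 7.2]{CJN}.

\begin{thm}\label{T:transf}
For every $\eps>0$ there is $\delta(n,\eps)>0$ with the following property. If $B_{1/\delta}(p)$ is $\delta$-regular, there is an $(n,\eps)$-splitting map $u:B_{20}(p)\to\bb R^n$ with $||u|-\sd(p,\cdot)|\le\eps$. Moreover, for all $x\in B_5(p)$ and $r\le5$ there is a matrix $T$ such that $Tu$ is an $(n,\eps)$-splitting map on $B_r(x)$.
\end{thm}

We turn to the Bishop--Gromov ratio $\mathcal V(y,\rho):=\Vol(B_\rho(y))/\omega_n\rho^n$, with $\mathcal V(y,0):=1$. Write $\sd_y:=\sd(y,\cdot)$. By Laplacian comparison, $\sigma_y:=(n+\kappa\sd_y^2)\Vol-\Delta(\sd_y^2/2)$ is a non-negative measure. We define
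\[
\cD(y,\rho):=\rho^{-n}\sigma_y(B_{8\rho}(y))+\kappa\rho^2.
\]
For a.e.\ $\rho$ we have $\sigma_y(B_\rho(y))=-\omega_n\rho^{n+1}\partial_\rho\mathcal V+\kappa\int_{B_\rho(y)}\sd_y^2$. Hence, for $0\le r'<r\le\kappa^{-1/2}$,
\begin{equation}\label{eq:drop}
\int_{r'}^r\cD(y,\rho)\frac{\de\rho}\rho\le C\big(\mathcal V(y,8r')-\mathcal V(y,8r)+C\kappa r^2\big),\qquad\cD(y,r)\le C\int_r^{2r}\cD(y,\rho)\frac{\de\rho}\rho.
\end{equation}
The following is a version of the sharp Poisson estimate of \cite{CJN}, with volume in place of entropy.

\begin{lemma}\label{L:Poisson}
Assume $\kappa\rho^2\le1$, $\mathcal V(y,\rho)\ge v$ and $\partial B_{20\rho}(y)\ne\emptyset$. Then there is a function $b$ on $B_\rho(y)$ with $\Delta b=n$, $|\nabla b|\le C(n,v)\rho$ and
\[
\fint_{B_\rho(y)}\Big(\rho^{-2}\big|b-\tfrac12\sd_y^2\big|+|\Hess b-g|^2+\Ric^\kappa(\nabla b,\nabla b)\Big)\le C(n,v)\,\cD(y,\rho).
\]
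\end{lemma}

\begin{proof}
Let $\rho=1$ and $\cD=\cD(y,1)$, and let constants depend on $v$. Solve $\Delta b=n$ in $B_8(y)$ with $\psi:=b-\sd_y^2/2\in W^{1,2}_0$. Then $|b|\le C$, and $|\nabla b|\le C$ on $B_4(y)$. The measure $\Delta\psi=\sigma_y-\kappa\sd_y^2\Vol$ has total variation at most $C\cD$. Testing with truncations of $\psi$ gives $\int_{\{|\psi|<k\}}|\nabla\psi|^2\le Ck\cD$ for all $k>0$. By Stampacchia's argument with the Sobolev inequality, $\|\psi\|_{W^{1,1}}\le C\cD$. Therefore
\[
|\nabla b|^2-2b=\langle\nabla\psi,\nabla b+\sd_y\nabla\sd_y\rangle-2\psi
\]
has norm at most $C\cD$ in $L^1(B_4(y))$. We conclude by integrating
$\frac12\Delta(|\nabla b|^2-2b)=|\Hess b-g|^2+\Ric(\nabla b,\nabla b)$
against a cut-off function.
\end{proof}

In the next theorem, (i) is \cite[Theorem 1.1]{CaM}. Item (ii) combines Shi's existence theorem with pseudolocality \cite[Theorem 10.1 and Corollary 10.2]{Per}, \cite[Theorem 8.1]{CTY} (see also \cite{He}). Item (iii) is \cite[Proposition 3.1]{BCW}. We say that a set is \emph{$\eta$-isoperimetric} if all smooth domains in it satisfy the Euclidean isoperimetric inequality up to a factor $1-\eta$.

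\begin{thm}\label{T:flow}
\begin{enumerate}[(i)]
\item If $B_r(x)$ is $\delta$-regular, then $B_{\delta r}(x)$ is $\Psi(\delta)$-isoperimetric.
\item For every $\eps\in(0,1)$ there is $\eta(n,\eps)>0$ with the following property. Let $(N^n,g_0)$ be complete with bounded curvature and $\R\ge-\eta$, and let all its balls of radius $1/\eta$ be $\eta$-isoperimetric. Then there is a complete Ricci flow $(g_t)_{t\in[0,1]}$ of bounded curvature with $|\Rm|\le\eps/t$, for which every $g_t$-ball of radius $\sqrt t$ has volume at least $ct^{n/2}$.
\item For such a flow, the fundamental solution of $\partial_t-\Delta-\R$ from $(y,s)$ to $(x,t)$ is at most $C(t-s)^{-n/2}\exp\big(-\sd_{g_s}(x,y)^2/C(t-s)\big)$, for $0\le s<t$.
\end{enumerate}
\end{thm}

Finally we recall the neck theorems of \cite[Section 2]{CJN}, for smooth manifolds and in codimension two (compare \cite[Section 2]{JL}). A ball $B_r(x)$ is \emph{$(k,\eta)$-symmetric} if it is $\eta r$-close to the ball around a vertex of a cone $\bb R^k\times C(Z)$. We write $\mathcal L_{x,r}$ for the image of the axis $\bb R^k\times\{o\}$ under the approximation. Let $\tau_n:=10^{-10n}\omega_n$.

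\begin{definition}
Let $\Ric\ge-(n-1)\delta^2$ and $\Vol(B_1(p))\geq v$. Let $\cC\subset B_2(p)$ be closed, with $p\in\cC$, and let $r_x>0$ for $x\in\cC$. The set $\cN=B_2(p)\setminus\bigcup_{x\in\cC}\bar B_{r_x}(x)$ is a \emph{$(\delta,\eta)$-neck region} if the following hold for all $x\in\cC$.
\begin{enumerate}[(n1)]
\item The balls $B_{\tau_n^2r_x}(x)\subset B_2(p)$ are pairwise disjoint.
\item The Bishop--Gromov ratios at $x$ at the radii $\delta r_x$ and $\delta^{-1}$ differ by less than $\delta^2$.
\item For $r_x\le r\le\delta^{-1}$, the ball $B_r(x)$ is $(n-2,\delta^2)$-symmetric but not $(n-1,\eta)$-symmetric.
\item If $r\ge r_x$ and $B_{2r}(x)\subset B_2(p)$, then $\mathcal L_{x,r}\subset B_{\tau_nr}(\cC)$ and $\cC\cap B_r(x)\subset B_{\tau_nr}(\mathcal L_{x,r})$.
\item The function $x\mapsto r_x$ is $\delta$-Lipschitz.
\end{enumerate}
Its \emph{packing measure} is $\m:=\sum_{x\in\cC}r_x^{n-2}\delta_x$. Neck regions at other scales are defined by rescaling.
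\end{definition}

\begin{thm}[Cheeger--Jiang--Naber]\label{T:neck}
Let $\eta>0$ and $\delta\le\delta(n,v,\eta)$.
\begin{enumerate}[(i)]
\item In a $(\delta,\eta)$-neck region, $C^{-1}r^{n-2}\le\m(B_r(x))\le Cr^{n-2}$ whenever $x\in\cC$, $r\ge r_x$ and $B_{2r}(x)\subset B_2(p)$.
\item If $\Ric\ge-(n-1)$ and $\Vol(B_1(p))\ge v$, then $B_1(p)\subset\bigcup_a(\cN_a\cap B_{r_a}(x_a))\cup\bigcup_bB_{r_b}(x_b)$. Here $r_a,r_b\le1$, each $\cN_a\subset B_{2r_a}(x_a)$ is a $(\delta,\eta)$-neck region, each $B_{2r_b}(x_b)$ is $(n-1,2\eta)$-symmetric, and $\sum r_a^{n-2}+\sum r_b^{n-2}\le C(n,v,\delta,\eta)$.
\end{enumerate}
\end{thm}

\section{Curvature estimates along the Ricci flow}\label{S3}

In this section and in Sections \ref{S41} and \ref{S42}, $\eps>0$ is small in terms of $n$, and $B_{1/\delta}(p)$ is $\delta$-regular with $\delta=\delta(n,\eps)$ sufficiently small. In particular Theorem \ref{T:transf} applies, $n\kappa\le\eps$, and by \eqref{eq:drop}
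\begin{equation}\label{eq:smalldrop}
\int_0^1\cD(y,\rho)\frac{\de\rho}\rho\le\eps\qquad\text{for all }y\in B_2(p).
\end{equation}

\subsection{Evolution of the total scalar curvature}

Choose $\ell=\ell(n,\eps)$ large and $\delta\ll\ell^{-2}$. Let $0\le\phi\le1$ be smooth, equal to $1$ on $B_\ell(p)$ and supported in $B_{2\ell}(p)$, with $|\nabla\phi|^2+|\Delta\phi|\le C\ell^{-2}$. Let $N$ be the component of $\{\phi>0\}$ containing $p$, and let $g_0:=\phi^{-2}g$. This metric has bounded curvature, and
\[
\R_{g_0}=\phi^2\R_g+2(n-1)\phi\Delta\phi-n(n-1)|\nabla\phi|^2\ge-C\ell^{-2}.
\]
The function $\log\phi$ is $(C/\ell)$-Lipschitz for $g_0$. Hence $g_0$ is complete, and on each of its balls of radius $\sqrt\ell$ it is $(1+C\ell^{-1/2})$-bi-Lipschitz to a constant multiple of $g$. By Theorem \ref{T:flow} we obtain a Ricci flow $(N,g_t)_{t\in[0,1]}$ with $|\Rm|\le\eps/t$ and $\R\ge-\eps$.

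From now on, $\sd$ and $B_\rho$ refer to $g_0$, which equals $g$ on $B_{100}(p)$. We write $\sd_t$ and $\Vol_t$ for the distance and volume of $g_t$. The Lipschitz bound for $\log\phi$ and Bishop--Gromov give $\Vol_0(B_\rho(y))\le C\rho^ne^{\eps\rho}$ for all $y$ and $\rho$. For $0<s\le t$,
\begin{equation}\label{eq:comp}
\Vol_t\le e^{\eps t}\Vol_0,\qquad\Vol_s\le(t/s)^{C\eps}\Vol_t,\qquad C^{-1}(\sd+\sqrt t)\le\sd_t+\sqrt t\le C(\sd+\sqrt t).
\end{equation}
The lower bound for $\sd_t$ is the distance distortion estimate \cite[Lemma 8.3]{Per}. For the upper bound, consider disjoint $g_t$-balls of radius $\sqrt t$ centred on a $g_0$-geodesic of length $\sqrt t$. They lie in one $g_0$-ball of radius $C\sqrt t$, so by volume there are at most $C$ of them.

At time $t$ the flow has bounded geometry at scale $\sqrt t$, so interior parabolic estimates hold at that scale. Let $\Box:=\partial_t-\Delta$. Let $P_{s,t}$ be the solution operator of $\Box f=0$ from time $s$ to time $t$, and let $P_t:=P_{0,t}$. We have $|\nabla P_tf|\le P_t|\nabla f|$. Since $\R\ge-\eps$, the Gaussian bound of Theorem \ref{T:flow}(iii) holds for the kernel of $P_{s,t}$. In particular $P_tf\le C\mathsf M_{\sqrt t}f$ for $f\ge0$, where
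\[
\mathsf M_\rho f(y):=\rho^{-n}\int e^{-10\,\sd(y,z)/\rho}f(z)\de\Vol_0(z).
\]
We shall use the weights $w_{x,r}:=e^{-\sd(x,\cdot)/r}$. Define
\[
S:=\R+2\eps\ge\max\{\eps,|\R|\},\qquad\mu_t:=S\,\Vol_t,\qquad F:=\R S-2|\Ric|^2.
\]
Then $\Box S=2|\Ric|^2$ and $\partial_t\mu_t=(\Delta S-F)\Vol_t$. We have $F\le0$ where $\R\le0$, and $2|\Ric|^2\ge(\R-\R_{n-2})^2$ everywhere. Therefore
\begin{equation}\label{eq:F}
F_+\le\frac{C\eps}tS,\qquad F_+\le2S\big((\R_{n-2})_++\eps\big).
\end{equation}

\begin{lemma}\label{L:mass}
Let $x\in N$, $r\le1$, $w=w_{x,r}$ and $0<s\le t\le r^2$.
\begin{enumerate}[(i)]
\item $\mu_s(w)\le C(t/s)^{C\eps}\mu_t(w)$.
\item If $f$ is Lipschitz with $|f|+r|\nabla f|\le w$, then
\[
\Big|\mu_s(f)-\mu_0(f)+\int_0^s\!\!\int fF\de\Vol_\tau\de\tau\Big|\le C(s/r^2)^{1/4}\mu_{r^2}(w).
\]
\item For $q\ge2$, $\big(r^{-n}\int w|\Rm|^q\de\Vol_s\big)^{1/q}\le C\sqrt\eps\,s^{-1}(s/r^2)^{3/(4q)}$.
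\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $|f|,|\nabla f|\le w$ and $f_t:=P_tf$. The gradient estimate, the Gaussian bound and interior estimates give $|\nabla f_t|+\sqrt t|\Hess f_t|\le Cw$, and hence $|f_t-f|\le C\sqrt t\,w$. Moreover
\begin{equation}\label{eq:massid}
\frac{\mathrm d}{\mathrm dt}\mu_t(f_t)=2\mu_t(\Delta f_t)-\int f_tF\de\Vol_t.
\end{equation}
For $\varphi_t:=P_tw$, Jensen's inequality also gives $\varphi_t\ge cw$. Thus
\begin{equation}\label{eq:weight}
cw\le\varphi_t\le Cw,\qquad|\Delta\varphi_t|\le Ct^{-1/2}\varphi_t.
\end{equation}
By \eqref{eq:F} and \eqref{eq:massid}, $\frac{\mathrm d}{\mathrm dt}\log\mu_t(\varphi_t)\ge-Ct^{-1/2}-C\eps/t$. This proves (i).

Integrating \eqref{eq:massid} for $\varphi_t$ over $[t/2,t]$ now bounds the integral of $F_-$ as well, so that
\begin{equation}\label{eq:Fint}
\int_{t/2}^t\int w\big(|F|+|\Ric|^2\big)\de\Vol_\tau\de\tau\le C\mu_t(w)\le Ct^{-C\eps}\mu_1(w).
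\end{equation}
To get (ii), integrate \eqref{eq:massid} over $[0,s]$ and replace $f_\tau$ by $f$. By (i) and \eqref{eq:Fint}, the errors from a dyadic interval $[t/2,t]$ are at most $Ct^{1/2-C\eps}\mu_1(w)$, and so is the error at the endpoint $t=s$.

For (iii), note that $\mu_1(w)\le C\eps$. Interior estimates for the linear equation $\Box\Ric=\Rm*\Ric$, together with \eqref{eq:Fint}, give
\[
\int w\big(|\Ric|^2+t^2|\nabla^2\Ric|^2\big)\de\Vol_t\le C\eps\,t^{-1-C\eps}.
\]
We have $|\partial_t|\Rm||\le C|\nabla^2\Ric|+C|\Ric|/t$. Integrating from $s$ to $1$ and using \eqref{eq:comp}, we find $\int w|\Rm|^2\de\Vol_s\le C\eps s^{-1-C\eps}\le C\eps s^{-5/4}$. Interpolation with $|\Rm|\le\eps/s$ gives (iii).
\end{proof}

\begin{lemma}\label{L:Hess}
If $v_0\in C_c^\infty(N)$ and $v_t=P_tv_0$, then $|\Hess v_t|^2\le2P_t|\Hess v_0|^2$.
\end{lemma}

\begin{proof}
The Hessian $h$ solves the Lichnerowicz heat equation, so $\Box|h|\le C_1|\Rm||h|$. We have
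\[
\int_0^tP_{s,t}|\Rm|(s)\de s\le C\sqrt\eps.
\]
Indeed, for $s\le t/2$ use the Gaussian bound and Lemma \ref{L:mass}(iii) with $r=\sqrt t$, and for $s\ge t/2$ use $|\Rm|\le2\eps/t$. By Duhamel's formula, the bounded solution of $\Box\zeta=2C_1|\Rm|\zeta$ with $\zeta(0)=1$ satisfies $1\le\zeta\le2$. This is Khasminskii's lemma. By concavity, $H:=(\zeta P_t|h_0|^2)^{1/2}$ satisfies $\Box H\ge C_1|\Rm|H$. The maximum principle gives $|h|\le H$.
\end{proof}

\subsection{Curvature bounds from harmonic coordinates}

Let $u$ be given by Theorem \ref{T:transf}, and let $\bar A(x,r)$ be the average over $B_r(x)$ of its Gram matrix. Then $\bar A(x,r)^{-1/2}u$ is a $(n,C\eps)$-splitting map on $B_r(x)$, with gradient bound $C$. Comparing consecutive scales, we get $\bar A(x,1)=\Id+O(\eps)$ and, for $x,y\in B_2(p)$ and $r\le\rho\le1$,
\begin{equation}\label{eq:Abar}
\lambda^{-C\eps}\bar A(x,\rho)\le\bar A(y,r)\le\lambda^{C\eps}\bar A(x,\rho),\qquad\lambda:=2(\rho+\sd(x,y))/r.
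\end{equation}
Fix $\Phi_0\in C_c^\infty(\{|z|<7\};\bb R^n)$ equal to the identity on $\{|z|\le6\}$. Let $\hat u:=\Phi_0(u)$, extended by zero to $N$. We define a density $\Gamma$, with values in the non-negative quadratic forms in $\xi\in\bb R^n$, by
\[
\Gamma(\xi):=\begin{cases}Q(\xi\cdot u)&\text{on }B_4(p),\\ \big(1+\sum_aQ(u_a)\big)|\xi|^2&\text{on }B_{10}(p)\setminus B_4(p),\\0&\text{elsewhere.}\end{cases}
\]
Its potentials are
\[
I(y,\rho):=\int\frac{\Gamma(z)}{(\rho+\sd(y,z))^{n-1}}\de\Vol_0(z),\qquad\cE(y,\rho):=\rho\,I(y,\rho).
\]
The annulus ensures that $I(y,\rho)\ge c\,\Id$ for $y\in B_{10}(p)$ and $\rho\le1$. Apply \eqref{eq:Green} to the Gram matrix of $u$, and use the chain rule outside $B_{11/2}(p)$. We obtain, on all of $N$,
\begin{equation}\label{eq:initial}
|\Hess(\xi\cdot\hat u)|^2\le C\,\Gamma(\xi),\qquad\big|\nabla|\nabla(\xi\cdot\hat u)|^2\big|\le C\,I(\cdot,0)(\xi).
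\end{equation}

\begin{definition}
For $x\in B_2(p)$ and $0<r\le1$, consider the eigenvalues of $\cE(x,r)$ with respect to $\bar A(x,r)$, in increasing order. We denote the $(n-2)$-th by $\gamma(x,r)$ and the last by $\theta(x,r)$.
\end{definition}

These quantities are unchanged when the metric and $u$ are rescaled together. Bochner's formula gives $\rho^{2-n}\int_{B_\rho(x)}\Gamma\le C\eps\bar A(x,\rho)$ for $\rho\le1$. Summing over dyadic annuli and using \eqref{eq:Abar},
\begin{equation}\label{eq:range}
cr\le\gamma(x,r)\le\theta(x,r)\le C(\eps+\sqrt r).
\end{equation}
Also, by \eqref{eq:Abar} and the form of the kernel,
\begin{equation}\label{eq:slow}
\gamma(y,r')\le C\big(1+\sd(x,y)/r\big)^n\gamma(x,r)\quad\text{if }r/8\le r'\le8r,\qquad\text{and likewise for }\theta.
\end{equation}

A \emph{blow-up sequence} consists of data as above with $\eps_j\to0$, together with points $x_j\in B_2(p_j)$ and radii $r_j\le\eps_j$. We always rescale it parabolically so that $r_j$ becomes $1$. We replace $\hat u$ by $U_j:=r_j^{-1}\bar A(x_j,r_j)^{-1/2}(\hat u-\hat u(x_j))$, transforming $\Gamma$ and $\cE$ accordingly, and we put $U_j(t):=P_tU_j$. On bounded sets, $U_j(0)$ is a Gromov--Hausdorff approximation to $\bb R^n$. It pushes $\Vol_0$ to a measure converging to Lebesgue measure, and its Gram matrix is bounded and tends to $\Id$ in $L^1$.

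The next lemma is close to known distance estimates under pseudolocality, such as those in \cite{HKRX}.

\begin{lemma}\label{L:chart}
Along a blow-up sequence, for each $t>0$, the maps $U_j(t)$ are charts on bounded sets, in which $g_t$ converges smoothly to the Euclidean metric. Moreover $U_j(t)-U_j(0)\to0$ uniformly on bounded sets.
\end{lemma}

\begin{proof}
By Hamilton's compactness theorem, the flows subconverge for $t>0$ to a static flat flow. It has Euclidean volume growth, so it is $\bb R^n$. By \eqref{eq:Abar}, $|\nabla U_j(0)|\le C(1+\sd(x_j,\cdot))$ everywhere. The Gaussian bound then gives
\[
|\nabla(\xi\cdot U_j(t))|^2\le P_t|\nabla(\xi\cdot U_j(0))|^2\to|\xi|^2.
\]
It also gives $|U_j(t)-U_j(0)|\le C_K\sqrt t$ on each bounded set $K$, for $t\le1$. Hence $U_j(t)$ subconverges smoothly to a $1$-Lipschitz caloric map on $\bb R^n\times(0,\infty)$, with a $1$-Lipschitz initial trace $U$.

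Since $\Vol_t\le(1+o(1))\Vol_0$, letting $j\to\infty$ and then $t\to0$ shows that $|U^{-1}(B)|\le|B|$ for every ball $B$. The open set $U^{-1}(B_\rho(U(y)))$ contains $B_\rho(y)$, so it must lie in $\bar B_\rho(y)$. Thus $U$ is an isometry, and the caloric limit equals $U$ at all times. The last claim follows from $|U_j(t)-U_j(0)|\le|U_j(t)-U_j(s)|+C_K\sqrt s$, letting $j\to\infty$ and then $s\to0$.
\end{proof}

The following estimate is the main result of this section. It is essential that the bounds are linear in $\gamma$ and $\theta$, which are quadratic in the Hessian.

\begin{proposition}\label{P:curv}
Let $x\in B_2(p)$ and $r\le\eps$. At the point $(x,r^2)$,
\[
r^2\R_{n-2}\le C\gamma(x,r),\qquad r^2|\Ric|\le C\theta(x,r).
\]
Moreover, at the same point, the function $v=P_t(\xi\cdot\hat u)$ satisfies
\begin{equation}\label{eq:linear}
r^2\big|2\Ric(\nabla v,\nabla v)-\Delta|\nabla v|^2\big|\le C\sqrt\eps\,\theta(x,r)\,\bar A(x,r)(\xi).
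\end{equation}
\end{proposition}

\begin{proof}
Let $k\in\{n-2,n\}$, and let $V\subset\bb R^n$ be spanned by the first $k$ eigenvectors of $\cE(x,r)$ with respect to $\bar A(x,r)$. By Lemma \ref{L:chart}, the Gram matrix of $P_{r^2}\hat u$ at $x$ lies between $\frac12\bar A(x,r)$ and $2\bar A(x,r)$ when $\eps$ is small. Choose a basis $\xi_1,\dots,\xi_k$ of $V$ that is orthonormal for this Gram matrix, and rescale so that $r$ becomes $1$.

Let $v_a:=P_s(\xi_a\cdot\hat u)$ and $h_a:=\Hess v_a$. Let $A$ be the Gram matrix of the $v_a$, so that $A(x,1)=\Id$. Put
\[
\Gamma_V:=\sum_a\Gamma(\xi_a),\qquad J(y,\rho):=\sum_aI(y,\rho)(\xi_a),\qquad e:=J(x,1).
\]
Then $e\le C\gamma(x,r)$ if $k=n-2$, and $e\le C\theta(x,r)$ if $k=n$.

\textbf{Step 1: bounds for $h$ and $A$.} Let $0<s\le1$. Lemma \ref{L:Hess}, \eqref{eq:initial} and interior estimates give, for every $m\geq0$,
\begin{equation}\label{eq:h}
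s^m|\nabla^mh|^2\le C_m\mathsf M_{\sqrt s}\Gamma_V\le C_ms^{-1/2}J(\cdot,\sqrt s).
\end{equation}
We have $\Box A_{ab}=-2\langle h_a,h_b\rangle$. Hence $|A-P_sA(0)|\le CsP_s\Gamma_V\le C\sqrt sJ(\cdot,\sqrt s)$. By \eqref{eq:initial}, also $|\nabla P_sA(0)|\le C\mathsf M_{\sqrt s}J(\cdot,0)\le CJ(\cdot,\sqrt s)$. Interior estimates for these two parts of $A$ yield
\begin{equation}\label{eq:A}
|\nabla A|+\sqrt s\,|\nabla^2A|+\sqrt s\,|\partial_sA|\le CJ(\cdot,\sqrt s).
\end{equation}
Integrate \eqref{eq:A} in time, and then along a geodesic at time $1$. This gives
\[
|A(y,s)-\Id|\le CJ(y,0)+C(1+\sd(x,y))^ne.
\]
Let $w=w_{x,1}$ and $\beta:=1+1/n$, and let $\|\cdot\|_q$ be the norm of $L^q(w\Vol_s)$. Since $\beta(n-1)<n$, Minkowski's inequality gives $\|J(\cdot,0)\|_\beta\le Ce$, including at $s=0$. Therefore
\begin{equation}\label{eq:norms}
\|h\|_2^2+s\|\nabla h\|_2^2+\|\nabla A\|_\beta+\|A-\Id\|_\beta\le Ce,
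\end{equation}
and the bound on $A-\Id$ also holds at $s=0$. On $B_1(x)\times[\frac12,1]$, the same four quantities are pointwise at most $Ce$.

\textbf{Step 2: an algebraic inequality.} Let $\mathcal T:=\frac12\R g-\Ric$. We claim that
\begin{equation}\label{eq:alg}
|\langle\mathcal T,h_a\rangle|\le C|\Rm|\big(|\nabla A|+|h||A-\Id|^{1/2}\big)+C|h||\nabla h|,
\end{equation}
and that the last term can be omitted if $k=n$. This is clear where $|A-\Id|>1/2$. Elsewhere, let $H$ be the span of the $\nabla v_a$. The identity
\begin{equation}\label{eq:Koszul}
2h_a(\nabla v_b,\nabla v_{b'})=\langle\nabla v_b,\nabla A_{ab'}\rangle+\langle\nabla v_{b'},\nabla A_{ab}\rangle-\langle\nabla v_a,\nabla A_{bb'}\rangle
\end{equation}
shows that $|h_a|_{H\times H}|\le C|\nabla A|$. This settles the case $k=n$.

Let $k=n-2$. By the Ricci identity, every component of $\Rm$ with an index in $H$ is $O(|\nabla h|)$. Let $K$ be the sectional curvature of the plane $H^\perp$. Up to errors $O(|\nabla h|)$, we then have $\Ric=Kg|_{H^\perp}$ and $\R=2K$. So all components of $\mathcal T$ outside $H\times H$ are $O(|\nabla h|)$, and \eqref{eq:alg} follows.

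\textbf{Step 3: the Laplacian of $v_a$.} Let $e':=e$ if $k=n-2$, and $e':=\sqrt\eps\,e$ if $k=n$. By \eqref{eq:alg}, \eqref{eq:norms} and H\"older's inequality,
\[
\|\langle\mathcal T,h_a\rangle\|_1\le Ce\big(\|\Rm\|_{n+1}+\|\Rm\|_{2n+2}\big)+Ces^{-1/2},
\]
again without the last term if $k=n$. By Lemma \ref{L:mass}(iii), the integral of the right-hand side over $s\in[0,1]$ is at most $Ce'$.

From $\Box\Delta v_a=2\langle\Ric,h_a\rangle$ we get
\begin{equation}\label{eq:q}
(\Box-\R)\Delta v_a=-2\langle\mathcal T,h_a\rangle.
\end{equation}
The term $\R\Delta v_a$ cancels against the evolution of the volume form. With $\varphi_s$ as in \eqref{eq:weight},
\[
\frac{\mathrm d}{\mathrm ds}\int\varphi_s|\Delta v_a|\de\Vol_s\le\frac C{\sqrt s}\int\varphi_s|\Delta v_a|\de\Vol_s+C\|\langle\mathcal T,h_a\rangle\|_1.
\]
At $s=0$, the function $\Delta v_a$ is supported outside the original ball $B_5(p)$. In terms of the original radius $r$, its weighted norm is thus at most $Cr^{-n}e^{-2/r}\le Cr^2$. This is at most $C\eps e$ by \eqref{eq:range}. Gronwall's inequality gives $\|\Delta v_a\|_1\le Ce'$ for all $s\le1$.

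On $B_1(x)\times[\frac12,1]$, the right-hand side of \eqref{eq:q} is pointwise at most $Ce'$. The interior gradient estimate now gives $|\nabla\Delta v_a|(x,1)\le Ce'$.

\textbf{Step 4: conclusion.} By Bochner's formula,
\[
2\Ric(\nabla v_a,\nabla v_b)=\Delta A_{ab}-2\langle h_a,h_b\rangle-\langle\nabla v_a,\nabla\Delta v_b\rangle-\langle\nabla v_b,\nabla\Delta v_a\rangle.
\]
At $(x,1)$ every term on the right is $O(e)$, and the $\nabla v_a$ are orthonormal. This proves the first two inequalities. If $k=n$, then \eqref{eq:Koszul} gives $|h|^2\le Ce^2\le C\sqrt\eps\,e$ at $(x,1)$, and \eqref{eq:linear} follows.
\end{proof}

Let $x\in B_1(p)$ and $r\le\eps$. Combine Proposition \ref{P:curv} with \eqref{eq:range} and \eqref{eq:slow} inside $B_2(p)$, and use $S\le C/r^2$ outside. With Lemma \ref{L:mass}(i), this gives
\begin{equation}\label{eq:massr}
\mu_s(w_{x,r})\le C(r^2/s)^{C\eps}\,\theta(x,r)\,r^{n-2}\qquad\text{for }0<s\le r^2.
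\end{equation}
The next section shows that the same bound holds at $s=0$, on $B_r(x)$ and without the factor $(r^2/s)^{C\eps}$.

\section{Integral estimates on almost Euclidean balls}\label{S4}

\subsection{Blow-up analysis}\label{S41}

\begin{definition}
A pair $(x,r)$ is a \emph{peak} if $\theta(x,\lambda r)\le\lambda^{1/4}\theta(x,r)$ for all dyadic $\lambda\in[1,1/r]$.
\end{definition}

Given any $(x,r)$, let $\lambda(x,r)$ be the smallest dyadic $\lambda\in[1,1/r]$ that maximizes $\lambda^{-1/4}\theta(x,\lambda r)$. Then $(x,\lambda(x,r)r)$ is a peak.

Consider a blow-up sequence of peaks with $x_j\in B_1(p_j)$. We write $\theta_j$ and $\gamma_j$ for the values at $(x_j,r_j)$, and $\cE_j(\lambda)$ for $\cE$ at $x_j$ and at the rescaled radius $\lambda$. Balls without a specified centre are centred at $x_j$, and we pass to subsequences freely. For fixed $\lambda$, the rescaled $\bar A(x_j,\lambda)$ tends to $\Id$. Hence $\limsup_j|\cE_j(\lambda)|/\theta_j\le\lambda^{1/4}$ for dyadic $\lambda\geq1$, in operator norm. We also have the tail bound
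\begin{equation}\label{eq:tail}
\int_{N\setminus B_\lambda}\frac{\Gamma}{(\lambda'+\sd(x_j,\cdot))^{n-1}}\de\Vol_0\le\frac{2^{n-1}}\lambda\,\cE_j(\lambda)\qquad\text{for all }\lambda'\geq0.
\end{equation}
It follows that $\theta_j^{-1}\Gamma\,\Vol_0$, pushed forward by $U_j(0)$, converges to a Radon measure $\bR$ on $\bb R^n$ with values in the non-negative quadratic forms, and that
\begin{equation}\label{eq:limit}
\frac{\cE_j(\lambda)}{\theta_j}\to\lambda\int\frac{\mathrm d\bR(z)}{(\lambda+|z|)^{n-1}},\qquad\tr\bR(B_\lambda)\le C\lambda^{n-2+1/4}\qquad(\lambda\ge1).
\end{equation}
Taking $\lambda=1$ shows that $\bR\ne0$.

\begin{lemma}\label{L:limit}
\begin{enumerate}[(i)]
\item For $t\in(0,1]$, the tensors $\Ric/\theta_j$ converge smoothly in the charts $U_j(t)$ to a limit $\bR(t)$. We have $\tr\bR(t)=\lim S/\theta_j>0$, and $\bR(t)\to\bR$ in distributions as $t\to0$.
\item The support of $\bR$ is not contained in an affine subspace of dimension $n-3$.
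\item Suppose that the forms $\bR$ vanish on a subspace $V$ of dimension $n-2$. Then $\bR=\mathfrak n\,\Pi$, where $\Pi$ is the orthogonal projection onto $V^\perp$ and the measure $\mathfrak n\ge0$ is invariant under translations by $V$. In particular, $\bR$ cannot vanish on a subspace of dimension $n-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A_j$ be the Gram matrix of $U_j(t)$, and let $B_j:=(A_j-A_j(x_j,1))/\theta_j$. We use \eqref{eq:h}--\eqref{eq:norms} with $k=n$. They show that $B_j(0)$ is bounded in $L^\beta_{\rm loc}(\Vol_0)$, and that $\|B_j(t)-B_j(0)\|_{L^1(K,\Vol_0)}\le C_K\sqrt t$ on bounded sets $K$. They also show that $B_j$ is locally bounded with all its derivatives for $t>0$.

Let $\mathbf B(t)$ be the weak limit of $U_j(0)_\#(B_j(t)\Vol_0)$. Then $\mathbf B(t)\to\mathbf B(0)$ as $t\to0$. By Lemma \ref{L:chart}, for $t>0$ the function $\mathbf B(t)$ is also the smooth limit of $B_j(t)$ in the charts $U_j(t)$.

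The tensors $\Ric/\theta_j$ are locally bounded for $t>0$ by Proposition \ref{P:curv}. They solve a linear parabolic equation, so they converge smoothly. By \eqref{eq:linear}, applied at nearby points and scales, the limit is $\bR(t)=\frac12\Delta\mathbf B(t)$.

After rescaling, $\kappa$ and the constant $S-\R$ are $O(r_j^2)$, hence $o(\theta_j)$ by \eqref{eq:range}. For $\Phi\in C_c^\infty(\bb R^n)$, Bochner's formula at time $0$ gives
\[
\frac2{\theta_j}\int\Phi(U_j)\,\Gamma\de\Vol_0=\int\sum_{a,b}\partial_{ab}\Phi(U_j)\,(A_j)_{ab}\,B_j\de\Vol_0+o(1).
\]
Here $A_j(0)\to\Id$ in every $L^q_{\rm loc}$ with $q<\infty$. Thus $\bR=\frac12\Delta\mathbf B(0)$, and $\bR(t)\to\bR$. Finally, $\tr\bR(t)=\lim S/\theta_j$ is non-negative and supercaloric, and it is non-zero for small $t$. It is positive by the strong minimum principle.

(ii) The contracted Bianchi identity passes to $\bR(t)$, and then to $\bR$:
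\begin{equation}\label{eq:Bianchi}
\dv\bR=\tfrac12\,\mathrm d\tr\bR.
\end{equation}
Suppose that $\bR$ is supported in $\{z_1=z_2=z_3=0\}$. Testing \eqref{eq:Bianchi} with $z_i\Phi\,\partial_i$ gives $\bR_{ii}=\frac12\tr\bR$ for $i=1,2,3$. Since $\bR\ge0$, this implies $\tr\bR\ge\frac32\tr\bR$. So $\bR=0$, a contradiction.

(iii) Since $\bR\geq0$, all its entries with an index in $V$ vanish. The $V$-components of \eqref{eq:Bianchi} then say that $\tr\bR$ is $V$-invariant. The other two components are the Cauchy--Riemann equations, in the variables of $V^\perp$, for the trace-free part of the $2\times2$ block. Integrate an entry of this part against a test function of the $V$-variables. We get an entire harmonic function on $\bb R^2$. By $V$-invariance of $\tr\bR$ and \eqref{eq:limit}, its $L^1$ norm on discs of radius $\lambda$ is $O(\lambda^{1/4})$. Hence it vanishes.
\end{proof}

Below, $C'$ and $c'$ are positive constants that may depend on the sequence, but not on $j$ or $\lambda$.

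\begin{lemma}\label{L:linearpart}
Let $L_j\to\infty$ and $e_j>0$. Let $b_j$ be functions on $B_{L_j}$ with constant Laplacians and with $\int_{B_{L_j}}Q(b_j)=o(e_j)$. Let $a_j+\xi_j\cdot U_j$ be the $L^2(B_1)$-projection of $b_j$ onto the affine functions of $U_j(0)$. Assume that
\begin{equation}\label{eq:growth}
\limsup_j\,\cE_j(\lambda)(\xi_j)/e_j\le C'\lambda^{1/2}\qquad\text{for every dyadic }\lambda\ge1.
\end{equation}
Then $\cE_j(1)(\xi_j)+\sup_{B_1}|\nabla(b_j-\xi_j\cdot U_j)|^2=o(e_j)$.
\end{lemma}

\begin{proof}
Let $\phi_j:=b_j-a_j-\xi_j\cdot U_j$ and $N_j^2:=e_j+\fint_{B_1}|\nabla\phi_j|^2$. On bounded sets, $\Delta\phi_j$ is a constant of size $o(N_j)$. For fixed $\lambda$ and large $j$, we have $\lambda^{2-n}\int_{B_\lambda}|\Hess\phi_j|^2\le C'\lambda^{1/2}e_j$. Applying the Poincar\'e inequality to $|\nabla\phi_j|$ on consecutive dyadic balls, we get $\fint_{B_\lambda}|\nabla\phi_j|^2\le C'\lambda^{1/2}N_j^2$.

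So $\phi_j/N_j$ subconverges to a harmonic function on $\bb R^n$ whose gradient grows sublinearly. This limit is affine and orthogonal to the affine functions, so it is zero. The gradient estimate gives $\sup_{B_\lambda}|\nabla\phi_j|=o(N_j)$ for every $\lambda$. In particular $N_j^2\le2e_j$ for large $j$.

Bochner's formula with a cut-off now gives $\int_{B_\lambda}Q(\phi_j)=o(e_j)$. Since $\Gamma(\xi_j)\le2Q(b_j)+2Q(\phi_j)$, also $\int_{B_\lambda}\Gamma(\xi_j)=o(e_j)$. By \eqref{eq:tail} and \eqref{eq:growth}, $\limsup_j\cE_j(1)(\xi_j)/e_j\le C'\lambda^{-1/2}$. Let $\lambda\to\infty$.
\end{proof}

For $r_0\le\eps$ we define a measure on $N$, consisting of the initial mass and all the mass created up to time $r_0^2$:
\begin{equation}\label{eq:nu}
\nu:=\mu_0+\int_0^{r_0^2}F_-\Vol_t\de t.
\end{equation}

\begin{proposition}\label{P:peak}
For every $\Lambda\ge1$ there are a dyadic number $L=L(n,\Lambda)\geq1$ and $\eps_0(n,\Lambda)\le1/(100L)$ such that the following hold if $\eps\le\eps_0$. Let $(x,r)$ be a peak with $x\in B_1(p)$ and $r\le\eps$.
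\begin{enumerate}[(i)]
\item $\theta(x,r)r^{n-2}\le C(n)\,\mu_{r^2}(B_r(x))$.
\item Let $b_1,\dots,b_{n-1}$ be functions on $B_{Lr}(x)$ with constant Laplacians and $|\nabla b_a|\le\Lambda$. If the average of their Gram matrix over $B_r(x)$ is at least $\frac12\Id$, then
\[
\theta(x,r)r^{n-2}\le L\int_{B_{Lr}(x)}\sum_aQ(b_a)\de\Vol_0.
\]
\item Let $r\le r_0\le\eps$. If $\gamma(x,\lambda r)\le\Lambda\lambda^{1/4}\gamma(x,r)$ for all dyadic $\lambda\in[1,1/r]$, then
\[
\theta(x,r)\gamma(x,r)r^{n-2}\le L^{n+3}\int_{B_{Lr}(x)}\cD(y,Lr)\de\nu(y).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Item (i) follows by contradiction from Lemma \ref{L:limit}(i). We show that (ii) and (iii) hold for all large $L$, with $\eps_0$ depending on $L$. Otherwise there is a blow-up sequence of counterexamples with $L_j\to\infty$ and $\eps_jL_j\to0$.

For (ii), apply Lemma \ref{L:linearpart} to each $b_a$, with $e_j=\theta_j$. The vectors $\xi_{a,j}$ are bounded, so \eqref{eq:growth} holds. By the conclusion of the lemma, their limits $\xi_a$ have Gram matrix at least $\frac12\Id$ and satisfy $\bR(\xi_a)=0$. This contradicts Lemma \ref{L:limit}(iii).

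We prove (iii) in two steps.

\textbf{Step 1: construction of $n-2$ splitting functions.} By Lemma \ref{L:limit}(ii), the support of $\bR$ contains affinely independent points $z_0,\dots,z_{n-2}$. Let $0\le\Phi_a\le1$ be bump functions with $\Phi_a(z_a)=1$. We take their supports so small that any choice of one point in each support is affinely independent. Put $f_a:=\Phi_a(U_j(0))$ near $x_j$, extended by zero. Lemma \ref{L:mass}(ii) and \eqref{eq:massr} give
\[
\nu(f_a)\ge\mu_s(f_a)-C's^{1/4}\theta_j\qquad\text{for }s\le1.
\]
As $j\to\infty$, $\mu_s(f_a)/\theta_j$ tends to $\int\Phi_a\tr\bR(s)$. As $s\to0$, this tends to $\int\Phi_a\de\tr\bR>0$. Fixing $s$ small, we find $\nu(f_a)\ge c'\theta_j$.

Since (iii) fails, there are points $y_a$ in the support of $f_a$ with $\cD(y_a,L_j)\le C'L_j^{-n-3}\gamma_j$. Let $b_a$ be given by Lemma \ref{L:Poisson} on $B_{L_j}(y_a)$. The functions $v_a:=b_a-b_0$, for $1\le a\le n-2$, are harmonic and satisfy
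\[
\int_{B_{L_j/2}}Q(v_a)\le C'L_j^{-3}\gamma_j,\qquad\int_{B_{L_j/2}}\big|v_a-\tfrac12(\sd_{y_a}^2-\sd_{y_0}^2)\big|\le C'L_j^{-1}.
\]
Thus they converge to affine functions with independent gradients. Let $\xi_{a,j}$ be their linear parts, as in Lemma \ref{L:linearpart}. These vectors converge to the same gradients. We claim that $\cE_j(1)(\xi_{a,j})=o(\gamma_j)$ for each $a$. By the min-max principle, this gives the contradiction $\gamma_j=o(\gamma_j)$.

\textbf{Step 2: proof of the claim.} Fix $a$, and write $\xi_j=\xi_{a,j}$ and $e_j:=\cE_j(1)(\xi_j)$. Suppose that $e_j\ge c'\gamma_j$ along a subsequence. It suffices to verify \eqref{eq:growth}, because Lemma \ref{L:linearpart} then gives $e_j=o(e_j)$.

If $\gamma_j\ge c'\theta_j$ along a further subsequence, \eqref{eq:growth} follows from the peak condition. So let $\gamma_j/\theta_j\to0$. Then $\bR$ vanishes on a subspace $V$ of dimension $n-2$. By Lemma \ref{L:limit}(iii) and \eqref{eq:limit}, $\cE_j(\lambda)/\theta_j\to\alpha(\lambda)\Pi$. The $V$-invariance of $\mathfrak n\ne0$ gives $\alpha(\lambda)\ge c'$ for all $\lambda\ge1$.

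Let $V_\lambda$ be spanned by the first $n-2$ eigenvectors of $\cE_j(\lambda)$. For fixed dyadic $\lambda$, large $j$ and all $\xi\in\bb R^n$,
\begin{equation}\label{eq:gap}
c'\theta_j\operatorname{dist}(\xi,V_\lambda)^2\le\cE_j(\lambda)(\xi)\le C'\lambda^{1/4}\big(\gamma_j|\xi|^2+\theta_j\operatorname{dist}(\xi,V_\lambda)^2\big).
\end{equation}
The upper bound uses the growth assumptions on both $\gamma$ and $\theta$. We have $\cE_j(\lambda)\le2^{n-2}\cE_j(2\lambda)$. Applying \eqref{eq:gap} to unit vectors of $V_{2\lambda}$, we see that the angle between $V_\lambda$ and $V_{2\lambda}$ is at most $C'\lambda^{1/8}(\gamma_j/\theta_j)^{1/2}$. Also $\operatorname{dist}(\xi_j,V_1)^2\le C'e_j/\theta_j$. Summing the angles, we get $\operatorname{dist}(\xi_j,V_\lambda)^2\le C'\lambda^{1/4}e_j/\theta_j$. The upper bound in \eqref{eq:gap} now gives \eqref{eq:growth}.
\end{proof}

\subsection{The mass estimate}\label{S42}

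\begin{proposition}\label{P:main}
If $\eps\le\eps_1(n)$, then for all $x_0\in B_{1/2}(p)$ and $r_0\le\eps$,
\[
\int_{B_{r_0}(x_0)}(\R_g^\kappa+1)\de\Vol_g\le C\,\theta(x_0,r_0)\,r_0^{n-2}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:range} and $n\kappa\le\eps$, it suffices to bound $\mu_0(B_{r_0}(x_0))$. Let $\nu$ be as in \eqref{eq:nu}, and rescale so that $r_0$ becomes $1$. The functions $\gamma$ and $\theta$ are then defined up to radius $1/r_0$, and they are bounded by $C$. Balls without a specified centre are centred at $x_0$. Put
\[
m:=\theta(x_0,1),\qquad f:=\min\{1,(2-\sd(x_0,\cdot))_+\},
\]
\[
Y(r):=\int f\,\gamma(\cdot,r)\de\mu_{r^2},\qquad X:=\int_0^1Y(r)\frac{\de r}r.
\]
Both $X$ and $\nu(f)$ are finite. Indeed the flow is smooth, and $\Gamma$ is bounded, so that $\gamma(\cdot,r)=O(\sqrt r)$ with a constant depending on the manifold. By \eqref{eq:massr}, $\mu_{r^2}(w_{x_0,1})\le Cr^{-C\eps}m$.

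By \eqref{eq:F}, \eqref{eq:range} and Proposition \ref{P:curv}, we have $F_+\le CS\gamma(\cdot,\sqrt t)/t$ on $B_2$. Lemma \ref{L:mass}(ii) therefore gives
\begin{equation}\label{eq:nuX}
\nu(f)\le Cm+\int_0^1\!\!\int fF_+\de\Vol_t\de t\le Cm+CX.
\end{equation}
It remains to bound $X$. Let $\Lambda$ be a large constant, chosen at the end, and let $L$ be given by Proposition \ref{P:peak}. Constants that depend on $L$ are written $C_L$.

\textbf{Step 1: changing the time.} We claim that for $r\le\rho\le1$,
\begin{equation}\label{eq:T}
\int f\,\gamma(\cdot,\rho)\de\mu_{r^2}\le C(\rho/r)^{C\eps}\big(Y(\rho)+\rho^{1/2}m\big).
\end{equation}
Let $\{y_i\}$ be a maximal $\rho$-separated subset of $B_2$, and let
\[
H:=\sum_i(f(y_i)+\rho)\,\gamma(y_i,\rho)\,w_{y_i,\rho}.
\]
By \eqref{eq:slow} and Lemma \ref{L:mass}(i), the left-hand side of \eqref{eq:T} is at most $C(\rho/r)^{C\eps}\mu_{\rho^2}(H)$. By \eqref{eq:slow} again, $H\le C(f\gamma(\cdot,\rho)+\rho)$ on $B_3$. Outside $B_3$ we have $H\le C\rho\,w_{x_0,1}$. This proves \eqref{eq:T}.

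\textbf{Step 2: reduction to peaks.} For $r\le1$ and dyadic $\lambda$, let $E_\lambda(r):=\{x\in B_2:\lambda(x,r)=\lambda\}$. If $\lambda r>1/L$, then on $E_\lambda(r)$
\[
\gamma(x,r)\le\theta(x,r)\le\lambda^{-1/4}\theta(x,\lambda r)\le C(Lr)^{1/4}.
\]
All such sets together contribute at most $C_Lr^{1/8}m$ to $Y(r)$.

Now let $\rho:=\lambda r\le1/L$. Let $\{x_i\}$ be a maximal $\rho$-separated subset of $E_\lambda(r)$, and put $\theta_i:=\theta(x_i,\rho)$ and $\gamma_i:=\gamma(x_i,\rho)$. We claim that
\begin{equation}\label{eq:topeak}
\int_{E_\lambda(r)}f\,\gamma(\cdot,r)\de\mu_{r^2}\le C\lambda^{-1/8}Z,\qquad Z:=\sum_i(f(x_i)+\rho)\,\theta_i\gamma_i\,\rho^{n-2}.
\end{equation}
Fix $i$, and let $\sigma$ be the restriction of $\mu_{r^2}$ to $E_\lambda(r)\cap B_\rho(x_i)$. For $x$ in this set and $\rho'\in[r,\rho]$, the definition of $\lambda(x,r)$ and \eqref{eq:slow} give $\theta(x,\rho')\le C(\rho'/\rho)^{1/4}\theta_i$. By \eqref{eq:massr}, every ball of radius $\rho'$ therefore has $\sigma$-measure at most
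\[
C\lambda^{C\eps}(\rho')^{n-2}(\rho'/\rho)^{1/4}\theta_i.
\]
Summing over dyadic annuli around a point $z\in N$, we obtain
\begin{equation}\label{eq:kernel}
\int\frac{r\de\sigma(x)}{(r+\sd(x,z))^{n-1}}\le C\lambda^{C\eps-1/4}\,\theta_i\,\frac{\rho^{n-1}}{(\rho+\sd(x_i,z))^{n-1}}.
\end{equation}
Let $\xi_1,\dots,\xi_{n-2}$ be the first eigenvectors of $\cE(x_i,\rho)$, orthonormal for $\bar A(x_i,\rho)$. By \eqref{eq:Abar} and the min-max principle, $\gamma(x,r)\le C\lambda^{C\eps}\sum_a\cE(x,r)(\xi_a)$ on $B_\rho(x_i)$. Multiply \eqref{eq:kernel} by $\sum_a\Gamma(z)(\xi_a)$ and integrate in $z$. This gives $\int\gamma(\cdot,r)\de\sigma\le C\lambda^{-1/8}\theta_i\gamma_i\rho^{n-2}$, and \eqref{eq:topeak} follows.

\textbf{Step 3: summing over peaks.} Each $(x_i,\rho)$ is a peak. So $\theta_i\rho^{n-2}\le C\mu_{\rho^2}(B_\rho(x_i))$ by Proposition \ref{P:peak}(i), and these balls have bounded overlap. The indices with $f(x_i)\le2L\rho$ thus contribute at most $C_L\rho^{1/2}m$ to $Z$. For all other indices, $f\ge f(x_i)/2$ on $B_{L\rho}(x_i)$. Those satisfying the assumption of Proposition \ref{P:peak}(iii) contribute at most
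\[
C_L\int f(y)\,\cD(y,L\rho)\de\nu(y).
\]
For each remaining index there is a dyadic $\lambda'\geq1$ with $\gamma_i\le\Lambda^{-1}(\lambda')^{-1/4}\gamma(x_i,\lambda'\rho)$. If $\lambda'\rho>1$, then $\gamma_i\le C\rho^{1/4}$, and such indices contribute at most $C\rho^{1/8}m$. By \eqref{eq:slow} and \eqref{eq:T}, the others contribute at most
\[
\frac C\Lambda\sum_{\lambda'\le1/\rho}(\lambda')^{-1/4}\int f\gamma(\cdot,\lambda'\rho)\de\mu_{\rho^2}\le\frac C\Lambda\sum_{\lambda'\le1/\rho}(\lambda')^{-1/8}\big(Y(\lambda'\rho)+(\lambda'\rho)^{1/2}m\big).
\]

\textbf{Step 4: absorption.} Insert these bounds into \eqref{eq:topeak}, integrate against $\mathrm dr/r$, and sum over $\lambda$. Using \eqref{eq:smalldrop}, we find
\[
X\le C_Lm+C_L\,\eps\,\nu(f)+\frac C\Lambda X,
\]
where $C$ does not depend on $\Lambda$. Choose $\Lambda=\Lambda(n)$ so that $C/\Lambda\le1/2$. This fixes $L=L(n)$. By \eqref{eq:nuX}, $\nu(f)\le Cm+C\eps\,\nu(f)$. For small $\eps$ we conclude that $\mu_0(B_1)\le\nu(f)\le Cm$.
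\end{proof}

\subsection{Proof of Theorem \ref{T1}}

The next proposition bounds the curvature on the set where a family of functions degenerates. Its statement does not involve the flow. We will use the case $k=n-1$ in Section \ref{S5}.

\begin{proposition}\label{P:deg}
Let $k\in\{n-1,n\}$ and $\Lambda\ge1$. There are $\delta_1,C>0$, depending on $n$ and $\Lambda$, with the following property. Let $B_{1/\delta_1}(p)$ be $\delta_1$-regular. Let $b_1,\dots,b_k$ be functions on $B_1(p)$ with constant Laplacians, $|\nabla b_a|\le\Lambda$ and Gram matrix $G$. Put $Q:=\sum_aQ(b_a)$. If $\fint_{B_1(p)}G\ge\Id$ and $\int_{B_1(p)}Q\le\delta_1$, then
\[
\int_{B_{1/2}(p)\cap\{\lambda_{\min}(G)<1/4\}}(\R^\kappa+1)\de\Vol\le C\int_{B_1(p)}(Q-1)_+\de\Vol.
\]
\end{proposition}

\begin{proof}
Fix $\eps$ and $L$ such that Propositions \ref{P:peak} and \ref{P:main} hold. Constants may depend on $\Lambda$, $\eps$ and $L$. Let $y\in B_{1/2}(p)$ with $\lambda_{\min}(G(y))<1/4$. All radii below are dyadic and, except for the peak scale $\rho'$, at most $1/4$. Put
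\[
q(\rho):=\rho^{2-n}\int_{B_\rho(y)}Q,\qquad\bar G(\rho):=\fint_{B_\rho(y)}G.
\]
We have $|\Delta G|\le C(Q+1)$. By \eqref{eq:Green} and the Poincar\'e inequality, for $\rho\le1/8$,
\begin{equation}\label{eq:incr}
|\bar G(\rho)-\bar G(\rho/2)|\le C\rho+C\sum_{\tilde\rho\ge\rho}\frac\rho{\tilde\rho}\,q(\tilde\rho).
\end{equation}
Choose $\rho_1$ such that the terms $C\rho$, summed over $\rho\le\rho_1$, are less than $1/10$. Since $|\nabla G|\le C\sqrt Q$, we have $\bar G(\rho)\ge\frac9{10}\Id$ for $\rho\ge\rho_1$ if $\delta_1$ is small.

Let $\rho_*$ be the smallest radius such that $\bar G(\rho)\ge\frac12\Id$ for all $\rho\ge\rho_*$. It exists because $G$ is continuous at $y$. Summing \eqref{eq:incr} over $\rho_*\le\rho\le\rho_1$ gives $\sum_{\rho\ge\rho_*}q(\rho)\ge c$. Now choose $\rho\ge\rho_*$ maximizing $\rho^{-1/8}q(\rho)$. Then $q(\rho)\ge c\rho^{1/8}$. Since also $q(\rho)\le\delta_1\rho^{2-n}$, we have $\rho\le\Psi(\delta_1)$. So we may assume that
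\begin{equation}\label{eq:stop}
5\rho\le\eps,\qquad\int_{B_\rho(y)}Q\le2\int_{B_\rho(y)}(Q-1)_+.
\end{equation}

We claim that $\theta(y,\rho)\le Cq(\rho)$. Let $\rho':=\lambda(y,\rho)\rho$, so that $\theta(y,\rho)\le(\rho/\rho')^{1/4}\theta(y,\rho')$. If $\rho'>\eps$, then $\theta(y,\rho)\le C\rho^{1/4}\le Cq(\rho)$. If $\rho'\le\eps$, Proposition \ref{P:peak}(ii) and the choice of $\rho$ give
\[
\theta(y,\rho')\le Cq(L\rho')\le C(\rho'/\rho)^{1/8}q(\rho).
\]
The claim follows. By Proposition \ref{P:main}, \eqref{eq:slow} and \eqref{eq:stop},
\[
\int_{B_{5\rho}(y)}(\R^\kappa+1)\le C\int_{B_\rho(y)}(Q-1)_+.
\]
Vitali's covering lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $x\in B_1(p)$. Let $s=s(n)$ be small, and let $\kappa+\vartheta\le\delta$ with $\delta$ small in terms of $s$. The ball $B_{1/2}(x)$ is $\Psi(\delta)$-regular. Choose $y_0=x$, and points $y_1,\dots,y_n$ corresponding to $s$ times an orthonormal basis. By \eqref{eq:drop}, $\cD(y_a,3s)\le C(\kappa+\vartheta)$.

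Let $b_a$ be given by Lemma \ref{L:Poisson} on $B_{3s}(y_a)$, and put $v_a:=2(b_a-b_0)/s$. These functions are harmonic on $B_s(x)$, and their gradients are bounded by a dimensional constant $\Lambda$ independent of $s$. Their Gram matrix $G$ is $\Psi(\delta)$-close to $4\,\Id$ on average, and $Q:=\sum_aQ(v_a)$ satisfies $\int_{B_s(x)}Q\le Cs^{n-2}(\kappa+\vartheta)$.

Take $s\le\delta_1/100$ and apply Proposition \ref{P:deg}, rescaled to $B_s(x)$, with $k=n$. It bounds the integral of $\R^\kappa$ over $B_{s/2}(x)\cap\{\lambda_{\min}(G)<1/4\}$ by $C(\kappa+\vartheta)$. On the rest of $B_{s/2}(x)$ we have $\R^\kappa\le4Q$ pointwise. Finally, cover $B_1(p)$ by boundedly many such balls.
\end{proof}

\section{Integral estimates on non-collapsed balls}\label{S5}

\subsection{Neck regions}

\begin{proposition}\label{P:neck}
Let $v,\eta>0$ and $\delta\le\delta(n,v,\eta)$, and put $\kappa=(n-1)\delta^2$. Every $(\delta,\eta)$-neck region $\cN\subset B_2(p)$ satisfies
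\[
\int_{\cN\cap B_1(p)}\R^\kappa\de\Vol\le C(n,v,\eta).
\]
\end{proposition}

\begin{proof}
Constants depend on $n$, $v$ and $\eta$. We may assume $r_p<1$, since otherwise $\cN\cap B_1(p)$ is empty. By Theorem \ref{T:neck}(i) and (n1), $\m(B_{7/4}(p))\le C$.

For $x\in\cC$ and $r_x\le s\le1$, the pointed space $(M,g/s^2,x)$ is $\Psi(\delta)$-close to $\bb R^{n-2}\times C(S^1)$, pointed on the axis. This follows from (n3) and the absence of codimension one singularities \cite{CC2}. The cone angle lies in $[c,2\pi-c]$. By (n3) and (n5), centres at distance $O(s)$ from $x$ are $\Psi(\delta)s$-close to the axis.

Let $\varrho:=\sd(\cdot,\cC)$, and let $r(\cdot)$ be a positive $\delta$-Lipschitz extension of $r_x$ to $M$. Put $\tau:=10^{-6}/n$ and $s_0:=2^{-10}$. Note that $\tau_n$ is much smaller than $\tau s_0$. By (n4) at $(p,1)$, the points of $B_1(p)$ with $\varrho\ge\tau s_0/4$ are at a definite distance from the axis. Theorem \ref{T1} bounds the integral of $\R^\kappa$ over these points. The rest of $\cN\cap B_1(p)$ lies in
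\[
\Omega:=\{z\in B_{6/5}(p):r(z)/4<\varrho(z)<\tau s_0\}.
\]

\textbf{Step 1: a cover and its functions.} For each dyadic $s\le s_0$, choose a maximal $s/2$-separated subset of $\{x\in\cC\cap B_{3/2}(p):r_x\le100\tau s\}$. Enumerate all these points as $x_i$, with scales $s_i$, and put
\[
W_i:=\{z\in B_{s_i}(x_i):\tau s_i/2<\varrho(z)<4\tau s_i\}.
\]
Choose smooth $0\le\chi_i\le1$ supported in $W_i$, with $|\nabla\chi_i|\le C/s_i$, and equal to $1$ on $B_{3s_i/4}(x_i)\cap\{\tau s_i\le\varrho\le2\tau s_i\}$. The sets $\{\chi_i=1\}$ cover $\Omega$. Each $W_i$ meets boundedly many $W_j$, and for these $s_i/8\le s_j\le8s_i$. By (n4), $W_i$ has distance at least $\tau s_i/4$ from the axis. By Theorem \ref{T:neck}(i), there are at most $Cs^{2-n}$ indices of scale $s$. In particular $\int_\Omega\varrho^{-1}\le C\sum s_i^{n-1}\le C$.

Set
\[
\cD_i:=s_i^{2-n}\int_{B_{s_i}(x_i)}\cD(y,100s_i)\de\m(y).
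\]
By \eqref{eq:drop} and volume convergence,
\begin{equation}\label{eq:sumD}
\sum_i\cD_is_i^{n-2}\le C,\qquad\cD_i\le\Psi(\delta).
\end{equation}
On the axis at $(x_i,s_i)$, consider the origin and $s_i/2$ times an orthonormal basis. By (n4), (n5) and Theorem \ref{T:neck}(i), the ball of radius $s_i/(100n)$ around each of these $n-1$ points has $\m$-measure at least $cs_i^{n-2}$. So it contains a centre $y_{i,a}$, $0\le a\le n-2$, with $\cD(y_{i,a},100s_i)\le C\cD_i$. Let $b_{i,a}$ be given by Lemma \ref{L:Poisson} on $B_{100s_i}(y_{i,a})$. Define
\[
X_{i,a}:=\frac{\nabla b_{i,a}}{s_i},\qquad\cG_i:=s_i^{-2}\sum_a\big(|\Hess b_{i,a}-g|^2+\Ric^\kappa(\nabla b_{i,a},\nabla b_{i,a})\big),
\]
\[
\cG:=\sum_i\mathbf 1_{W_i}\cG_i,\qquad\cP:=\sum_{i,a}\chi_i^2\,X_{i,a}\otimes X_{i,a}.
\]
We have $|X_{i,a}|\le C$, and the integral of $\cG_i$ over the common domain of the $b_{i,a}$ is at most $C\cD_is_i^{n-2}$. Hence $\int\cG\le C$. Also $\tr(\Ric^\kappa\circ\cP)\le\cG$. Let $p_1\le p_2$ be the two smallest eigenvalues of $\cP$.

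\textbf{Step 2: the eigenvalue $p_1$ is small.} We claim that
\begin{equation}\label{eq:p1}
\int_\Omega p_1\varrho^{-2}\de\Vol\le C.
\end{equation}
Fix $i$, let $B:=B_{2s_i}(x_i)$, and put $v_a:=(b_{i,a}-b_{i,0})/s_i$ for $a\ge1$. These harmonic functions are close to uniformly independent affine functions on the factor $\bb R^{n-2}$. Let $\phi$ be harmonic on $B$, with $\int_B\langle\nabla\phi,\nabla v_a\rangle=0$ for all $a$. Then, for small $\delta$,
\begin{equation}\label{eq:spectral}
\int_B|\nabla\phi|^2\le Cs_i^2\int_B|\Hess\phi|^2.
\end{equation}
Similar arguments appear in \cite{CJN,JL}. Suppose that \eqref{eq:spectral} fails along a sequence with $\delta\to0$, normalized by $s_i=1$ and $\fint_B|\nabla\phi|^2=1$, so that $\Hess\phi\to0$ in $L^2$. By the Poincar\'e inequality, $|\nabla\phi|\to1$ in $L^2$ and $\langle\nabla\phi,\nabla v_a\rangle\to0$ in $L^1$. After orthonormalization, $(v_1,\dots,v_{n-2},\phi)$ are $(n-1,o(1))$-splitting maps near $x_i$, with bounded gradients. So the limit cone splits off $\bb R^{n-1}$ at its vertex. This is impossible for a cone angle less than $2\pi$.

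Now let $W_j$ meet $W_i$. Each $b_{j,a'}$ is defined on $B$. Choose constants $\alpha_a$ such that
\[
\phi_{j,a'}:=(b_{j,a'}-b_{i,0})/s_i-\sum_a\alpha_av_a
\]
satisfies the orthogonality conditions. Then $|\alpha_a|\le C$, and \eqref{eq:spectral} gives $\int_B|\nabla\phi_{j,a'}|^2\le C(\cD_i+\cD_j)s_i^n$. At a point of $W_i$, evaluate $\cP$ on a unit vector orthogonal to the $n-1$ vectors $X_{i,a}$. This gives $p_1\le C\sum_{j,a'}|\nabla\phi_{j,a'}|^2$. Now \eqref{eq:p1} follows from \eqref{eq:sumD}.

\textbf{Step 3: the eigenvalue $p_2$ is mostly large.} Let $G_i$ be the Gram matrix of the vectors $X_{i,a}$. On the model cone, the points $y_{i,a}$ are uniformly affinely independent points of the axis. So the corresponding matrix is at least $4c_1\Id$ at points of $B_{2s_i}(x_i)$ whose distance from the axis is at least $\tau s_i/8$, where $c_1=c_1(n)>0$.

Cover $W_i$ by boundedly many balls $B_{\sigma s_i/2}(z)$ with $z\in W_i$, where $\sigma>0$ is a small constant. Rescale $B_{\sigma s_i}(z)$ to unit size and consider the functions $b_{i,a}/(\sqrt{c_1}\,\sigma s_i^2)$. Their Gram matrix is $G_i/c_1$, and their gradient bound $\Lambda$ does not depend on $\sigma$. They satisfy $Q\le C\sigma^2(1+s_i^2\cG_i)$. Choose first $\sigma$ and then $\delta$ small. Then all the assumptions of Proposition \ref{P:deg} hold with $k=n-1$, and $(Q-1)_+\le Cs_i^2\cG_i$. Consequently
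\[
\int_{W_i\cap\{\lambda_{\min}(G_i)<c_1/4\}}(\R^\kappa+s_i^{-2})\de\Vol\le C\cD_is_i^{n-2}.
\]
Where $\chi_i=1$ we have $p_2\ge\lambda_{\min}(G_i)$. Where $p_1>c_1/32$ we have $\R^\kappa\le C\cG$ and $\varrho^{-2}\le Cp_1\varrho^{-2}$. By \eqref{eq:sumD} and \eqref{eq:p1}, it follows that
\begin{equation}\label{eq:bad}
\int_{\mathcal B}(\R^\kappa+\varrho^{-2})\de\Vol\le C,\qquad\mathcal B:=\Omega\cap\big(\{p_2<c_1/4\}\cup\{p_1>c_1/32\}\big).
\end{equation}

\textbf{Step 4: the last direction.} Let $\Theta\in[0,1]$ be a Lipschitz function of $(p_1,p_2)$ that equals $1$ on $\Omega\setminus\mathcal B$ and is supported in $\{p_1<c_1/16,\ p_2>c_1/8\}$. On the latter set, the eigenspace of $p_1$ is a smooth line field. Let $E$ be a local unit section of it; all expressions below are independent of its sign. Since $\cP\ge c$ on $E^\perp$,
\begin{equation}\label{eq:trace}
\R^\kappa\le\Ric(E,E)+\kappa+C\cG.
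\end{equation}
For a unit vector $Y$ we have $\nabla_YX_{i,a}=Y/s_i+O(\sqrt{\cG_i})$ and $|\nabla_YE|\le C|(\nabla_Y\cP)E|$. Hence
\[
|\nabla E|+|\nabla\Theta|\le C|\nabla\cP|\le C(\varrho^{-1}+\sqrt\cG).
\]
If $Y\perp E$, the estimate improves. Indeed, then $\langle\nabla_YX_{i,a},E\rangle=O(\sqrt{\cG_i})$, and every other term of $(\nabla_Y\cP)E$ contains a factor $\chi_i\langle X_{i,a},E\rangle=O(\sqrt{p_1})$. Thus
\begin{equation}\label{eq:horizontal}
|\nabla_YE|^2\le C(\cG+p_1\varrho^{-2})\qquad\text{for unit }Y\perp E.
\end{equation}
We use the classical identity
\[
\Ric(E,E)=\dv\big(\nabla_EE-(\dv E)E\big)+(\dv E)^2-\tr(\nabla E\circ\nabla E).
\]
The endomorphism $\nabla E$ takes values in $E^\perp$. So the last two terms involve only the derivatives in \eqref{eq:horizontal}.

Let $\zeta$ be the product of three Lipschitz cut-offs. The first vanishes for $\varrho\le r/3$ and equals $1$ for $\varrho\ge r/2$. The second equals $1$ for $\varrho\le\tau s_0/4$ and vanishes for $\varrho\geq\tau s_0/2$. The third equals $1$ on $B_1(p)$ and vanishes outside $B_{11/10}(p)$. Then $\zeta$ has compact support in $\Omega$, and $\zeta=1$ on $\cN\cap B_1(p)\cap\{\varrho\le\tau s_0/4\}$. Moreover
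\[
|\nabla\zeta|\le C+C\varrho^{-1}\mathbf 1_{\Omega'},\qquad\Omega':=\Omega\cap\{\varrho\le r/2\}.
\]
Each point of $\Omega'$ lies in some ball $B_{r_x}(x)$ with $x\in\cC\cap B_{3/2}(p)$ and $\varrho\ge r_x/5$. Hence $\int_{\Omega'}\varrho^{-2}\le C\m(B_{3/2}(p))\le C$. Since $\nabla\Theta=0$ a.e.\ outside $\mathcal B$, integration by parts gives
\begin{align*}
\int\zeta\Theta\,\Ric(E,E)&\le C\int|\nabla(\zeta\Theta)|\big(\varrho^{-1}+\sqrt\cG\big)+C\int_\Omega\big(\cG+p_1\varrho^{-2}\big)\\
&\le C\int_{\Omega'\cup\mathcal B}\varrho^{-2}+C\int_\Omega\big(\varrho^{-1}+\cG+p_1\varrho^{-2}\big)\le C.
\end{align*}
By \eqref{eq:trace}, $\int\zeta\Theta\,\R^\kappa\le C$. Together with \eqref{eq:bad}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{T2} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{T2}]
By Bishop--Gromov, all balls of radius at most $1$ centred in $B_5(p)$ have volume ratio at least $v'=v'(n,v)>0$. Non-collapsed limits have no singularities of codimension one \cite{CC2}. So an $(n-1,2\eta)$-symmetric ball $B_{2r}(x)$, with $\kappa r^2\le\eta$ and with this volume bound, is $\Psi(\eta)$-regular. We fix $\eta=\eta(n,v)$ so small that Theorem \ref{T1} and a covering give $\int_{B_r(x)}|\Ric|\le Cr^{n-2}$ on such balls. Then we fix $\delta=\delta(n,v)$ such that $(n-1)\delta^2\le\eta$ and such that Theorem \ref{T:neck} and Proposition \ref{P:neck} hold.

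Cover $B_1(p)$ by $C(n,v)$ balls of radius $\delta$, and rescale each of them to unit size. Then $\Ric\ge-(n-1)\delta^2$. Theorem \ref{T:neck}(ii) and the scale-invariant form of Proposition \ref{P:neck} bound the integral of $|\Ric|$ over each rescaled ball by
\[
C(n,v)\Big(\sum_ar_a^{n-2}+\sum_br_b^{n-2}\Big)\le C(n,v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Every ball has volume ratio at least $\alpha$. Rescale $B_r(x)$ to unit size, and let $\delta(n)$ be the constant of Theorem \ref{T1}. If $1-\alpha\le\delta(n)$, apply Theorem \ref{T1} with $\kappa=0$ and $\vartheta=1-\alpha$. Otherwise apply Theorem \ref{T2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By Theorem \ref{T2} and scaling, $\int_{B_r(x_j)}|\R_{g_j}|\le Cr^{n-2}$ for $r\le1$, with $C$ depending on $n$, $v$ and a bound for $\sd(p_j,x_j)$. This gives the limit $\mu$ and the bound on its density ratios. By Theorem \ref{T1} and volume convergence, for small $r$ we also have
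\[
r^{2-n}|\mu|(B_r(x))\le C\Big(r^2+\sup_{y\in B_{3r}(x)}\big(1-\mathcal H^n(B_r(y))/\omega_nr^n\big)_+\Big),
\]
provided that the right-hand side is small. At a regular point the right-hand side tends to $0$. If $X$ is a smooth Riemannian manifold, it is $O(r^2)$, locally uniformly in $x$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} L.~Ambrosio, H.~M.~Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa 25 (1997).
\bibitem{Ant} G.~Antonelli, \emph{Universal volume growth bounds from positive intermediate curvature}, arXiv:2608.14507.
\bibitem{BCW} R.~Bamler, E.~Cabezas-Rivas, B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).
\bibitem{CaM} F.~Cavalletti, A.~Mondino, \emph{Almost Euclidean isoperimetric inequalities in spaces satisfying local Ricci curvature lower bounds}, Int. Math. Res. Not. (2020).
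\bibitem{CTY} A.~Chau, L.-F.~Tam, C.~Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).
\bibitem{CC1} J.~Cheeger, T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CC2} J.~Cheeger, T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CJN} J.~Cheeger, W.~Jiang, A.~Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{HCheng} H.~Cheng, \emph{Unbounded normalized scalar curvature integrals in dimension four}, arXiv:2609.10323.
\bibitem{LCheng} L.~Cheng, \emph{Pseudolocality theorems of Ricci flows on incomplete manifolds}, arXiv:2210.15397.
\bibitem{Col} T.~H.~Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
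\bibitem{CM} A.~Cucinotta, A.~Mondino, \emph{On manifolds with almost non-negative Ricci curvature and integrally-positive $k^{th}$-scalar curvature}, arXiv preprint (2025).
\bibitem{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
\bibitem{HZ} T.~Hao, J.~Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem{He} F.~He, \emph{Existence and applications of Ricci flows via pseudolocality}, arXiv:1610.01735.
\bibitem{Hoc} R.~Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed $3$-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.
\bibitem{Hon} S.~Honda, \emph{Ricci curvature and $L^p$-convergence}, J. Reine Angew. Math. 705 (2015).
\bibitem{HKRX} H.~Huang, L.~Kong, X.~Rong, S.~Xu, \emph{Collapsed manifolds with Ricci bounded covering geometry}, arXiv:1808.03774.
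\bibitem{JL} W.~Jiang, G.~Liu, \emph{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.
\bibitem{JN} W.~Jiang, A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem{Koi} R.~Koirala, \emph{Volume growth under positive intermediate curvature and a Ricci lower bound}, arXiv:2608.17977.
\bibitem{KZ} B.~Kong, X.~Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.
\bibitem{LNN} M.-C.~Lee, A.~Naber, R.~Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).
\bibitem{LS} G.~Liu, G.~Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022).
\bibitem{Nab} A.~Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020).
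\bibitem{Per} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Pet} A.~Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).
\bibitem{Xu} G.~Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\bibitem{Yau} S.-T.~Yau, \emph{Open problems in geometry}, in: Chern, a Great Geometer of the Twentieth Century, International Press (1992).
\end{thebibliography}

\end{document}
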